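\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Completeness of the Bethe Ansatz for sinh-Gordon]{Completeness of the Bethe Ansatz for the sinh-Gordon field theory.\\ The weakly coupled case}
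\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hamiltonian of the sinh-Gordon quantum field theory on a circle, as defined by the path integral. For small coupling and arbitrary length of the circle, we construct a basis of eigenvectors, each of which carries an entire solution of the quantum Wronskian relation. We deduce Teschner's conjecture in this regime: the whole spectrum, with its multiplicities, is given by the Bethe Ansatz with real roots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The ODE/IM correspondence \cite{DT,BLZ01} produces solutions of Bethe Ansatz equations from spectral problems for linear differential operators. Masoero, Raimondo and Valeri \cite{MRV} carried this out for connections with values in any simply-laced affine Lie algebra, and found the masses of affine Toda field theory in the asymptotics of their spectral determinants. A version for massive theories was proposed in \cite{LZ}.

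The meaning of these constructions for quantum field theory rests on a further statement, the \emph{completeness} of the Bethe Ansatz: its solutions should label all the eigenstates of the Hamiltonian and give their energies. For the conformal quantum KdV model, results in this direction are in \cite{CM,MR}. In an interacting massive theory the problem is of a different kind, since the Hamiltonian is defined by a path integral and no finite dimensional invariant subspace is known in advance.

The basic test is the affine Toda theory of type $A_1$, that is the sinh-Gordon model, with action
\[
\int\Big(\frac1{4\pi}|\nabla\phi|^2+2\mu\cosh 2b\phi\Big)\,d^2z .
\]
Al.~Zamolodchikov \cite{Zam06} and Lukyanov \cite{Luk} described its vacuum on a circle of length $R$ by the thermodynamic Bethe Ansatz. Starting from the lattice model of \cite{BT}, Teschner conjectured a description of the entire spectrum \cite[Claim 1, Conjectures 1 and 2]{Tes}. Guillarmou, Gunaratnam and Vargas \cite{GGV} constructed the Hamiltonian $H_R$, proved that its spectrum is discrete, and posed the derivation of Teschner's formulas as an open problem. Other recent rigorous work concerns functional inequalities and decay of correlations \cite{ABBD}, and the form factor bootstrap in infinite volume \cite{Koz}.

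\medskip
In this paper we prove Teschner's conjecture for small $b$. Put
\begin{equation}\label{eq:mass}
\beta=1+b^2,\quad \delta=\frac{\pi b^2}{\beta},\quad
m=\frac{4\sqrt\pi}{\Gamma(\frac1{2\beta})\Gamma(1+\frac{b^2}{2\beta})}
\Big(-\frac{\pi\mu\,\Gamma(1+b^2)}{\Gamma(-b^2)}\Big)^{\frac1{2\beta}},\quad r=mR .
\end{equation}
Here $m$ is the mass predicted in \cite{Zam95}. We also set
\[
\mathsf s(x)=\log\frac{\cosh x-\sin\delta}{\cosh x+\sin\delta},\qquad
\mc K(x)=\frac1\pi\,\frac{\sin\delta\cosh x}{\sinh^2x+\sin^2\delta}.
\]
A \emph{label} is a finite, possibly empty, sequence of integers $\bk=(k_1\le\dots\le k_N)$. The Bethe Ansatz equations with label $\bk$ are the following equations for real numbers $\theta_1<\dots<\theta_N$ and a bounded function $\mc L=\log(1+Y)>0$ on $\mb R$:
\begin{gather}
\log Y(x)=-r\cosh x+\sum_{a}\mathsf s(x-\theta_a)+(\mc K*\mc L)(x),\label{eq:TBA}\\
r\sinh\theta_a+2\sum_{c}\arctan\frac{\sinh(\theta_a-\theta_c)}{\sin\delta}+\frac{(\mathsf s'*\mc L)(\theta_a)}{2\pi}
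=2\pi\Big(k_a+a-\frac{N+1}2\Big).\label{eq:BA}
\end{gather}

\begin{theorem}\label{thm:main}
There is an absolute constant $b_0>0$ such that, for $0<b<b_0$ and all $\mu,R>0$, the Hamiltonian $H_R$ has an orthonormal basis of eigenvectors $\Psi_\bk$, one for each label $\bk$. The vector $\Psi_\bk$ has momentum $\frac{2\pi}R\sum_ak_a$ and energy
\begin{equation}\label{eq:energy}
E_\bk(R)=\frac{m^2R}{8\sin\delta}+m\sum_a\cosh\theta_a-\frac m{2\pi}\int_{\mb R}\mc L(x)\cosh x\,dx ,
\end{equation}
where $(\theta_a,\mc L)$ solves \eqref{eq:TBA}--\eqref{eq:BA}. For $mR\ge1$ these equations have exactly one solution. The function $E_\bk$ is real analytic on $(0,\infty)$.
\end{theorem}

Thus for $mR<1$ the relevant solution is obtained by continuation from large $R$, which is also the prescription of \cite{Tes}. The $\theta_a$ are the zeros, in the strip $|\Im\theta|\le\pi/2$, of an entire function $Q$ attached to $\Psi_\bk$. It satisfies the quantum Wronskian relation
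\begin{equation}\label{eq:QQ}
Q(\theta+\tfrac{i\pi}2)Q(\theta-\tfrac{i\pi}2)-Q(\theta+\tfrac{i\pi}2-i\delta)Q(\theta-\tfrac{i\pi}2+i\delta)=1 ,
\end{equation}
and \eqref{eq:BA} is the logarithm of the $A_1$ Bethe Ansatz equation $Q(\theta_a+i\delta)=-Q(\theta_a-i\delta)$.

\medskip
We now describe the content of the sections. In Section \ref{sec:H} we recall the construction of the Hamiltonian and extend its eigenfunctions to complex fields. We define the candidate $Q$-functions as overlaps with a family of boundary states. These are modelled on the B\"acklund kernels of \cite{PG,BCZ}.

\medskip
Section \ref{sec:LY} contains a Lee--Yang theorem for exponential interactions, which controls the overlaps when they are oscillatory integrals. It combines duplication of variables \cite{Gin} with the idea behind Bondesson's hyperbolic complete monotonicity \cite{Bon}.

\medskip
In Section \ref{sec:T} we construct commuting transfer operators on each eigenspace and prove Baxter's relation (Theorem \ref{thm:T}). At a formal level these operators go back to \cite{BLZ96,BLZ97}, and their description as movable defect lines to \cite{Run}. The convergence of the series defining them is proved in Appendix \ref{app}.

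\medskip
Section \ref{sec:ODE} treats the conformal limit. There the ODE/IM correspondence expresses a boundary partition function as a spectral determinant, and this fixes the constants in \eqref{eq:mass}.

\medskip
In Section \ref{sec:Q} we derive \eqref{eq:QQ} and \eqref{eq:energy} for every eigenstate. In Section \ref{sec:complete} we show that the roots are real and that each label occurs exactly once.

\medskip
Two questions are left open. The conjecture is expected to hold for all $b<1$, whereas our estimates need $b<b_0$, and we have not computed $b_0$. Also, for $mR<1$ we do not exclude that \eqref{eq:TBA}--\eqref{eq:BA} have further solutions which correspond to no state.

Throughout, $b$ is smaller than an absolute constant, which we decrease finitely many times. Constants $C$ may depend on $b$, on $\mu$ and on the state, unless they are called absolute.

\section{The Hamiltonian and its eigenfunctions}\label{sec:H}
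This section fixes the probabilistic setting. We follow \cite{GGV} for the model and \cite{RV} for Gaussian multiplicative chaos.

\subsection{The semigroup}
Let $\mb T=\mb R/2\pi\mb Z$. For a distribution $\phi=\sum\phi_ne^{inx}$ we write $\langle h,\phi\rangle=\frac1{2\pi}\int h\phi$ and $\partial_n=\partial/\partial\phi_n$. Let $\nu$ be the measure on real distributions under which $\phi_0$ has Lebesgue measure and the $\phi_n$, $n>0$, are independent complex Gaussians with $\mb E|\phi_n|^2=1/2n$. The measure $\nu_N$ is defined in the same way with $\mb E|\phi_n|^2=1/n$. On $L^2(\nu)$ we have the free Hamiltonian and the momentum
\[
H_0=-\frac12\sum_{n\in\mb Z}\partial_n\partial_{-n}+\sum_{n\in\mb Z}|n|\phi_n\partial_n,\qquad P=\sum_{n\in\mb Z}n\phi_n\partial_n .
\]
The kernel $K^0_L(\phi,\psi)$ of $e^{-LH_0}$ is a constant multiple of
\begin{equation}\label{eq:K0}
\exp\Big(-\frac{(\phi_0-\psi_0)^2}{2L}-\sum_{n\ne0}\frac{|n|}2\Big[(\coth|n|L-1)(\phi_n\phi_{-n}+\psi_n\psi_{-n})-\frac{2\phi_n\psi_{-n}}{\sinh|n|L}\Big]\Big).
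\end{equation}

Let $\Phi$ be the Gaussian free field on $[0,L]\times\mb T$, with a Dirichlet or a Neumann condition at each end. With $z=t+ix$, we write its covariance as $G=G^0+G^\reg$, where $G^0(z,z')=-\log|2\sinh\frac{z-z'}2|$. Put $\gamma=2b$ and
\[
A_\pm(d^2z)=e^{\gamma^2G^\reg(z,z)/2}\,\wick{e^{\pm\gamma\Phi(z)}}\,d^2z,\qquad
V(f)=\mu\int\big(e^{\gamma f}dA_++e^{-\gamma f}dA_-\big).
\]
Since $b$ is small, $A_\pm=dt\,A^t_\pm(dx)$, where $A^t_\pm$ is continuous in $t$ in mean square. For any fixed even $p$, the moment formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:mom}
\Big\|\int g\,dA^t_\pm\Big\|_p\le C\,e^{\gamma^2G^\reg(t,t)/2}\|g\|_{L^2(\mb T)} .
\end{equation}
The exponential is of order $t^{2b^2}$ near a Dirichlet end $t=0$, and $t^{-2b^2}$ near a Neumann end.

The Hamiltonian $H=H(\mu)$ is defined by the kernel of $e^{-LH}$,
\begin{equation}\label{eq:K}
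K_L(\phi,\psi)=K^0_L(\phi,\psi)\,\mb E\,e^{-V(f)},
\end{equation}
where both ends are Dirichlet and $f$ is harmonic with boundary values $\phi,\psi$. By \cite[Theorem 1.1]{GGV}, $H$ is self-adjoint with discrete spectrum, and its lowest eigenvalue is simple with a positive eigenfunction $\Psi_0$. It is the form sum of $H_0$ and $\mu$ times a positive potential, and it commutes with $P$. On a circle of length $R$ one has
\[
H_R=\frac{2\pi}R\Big(H\big(\mu(R/2\pi)^{2\beta}\big)-\frac1{12}\Big),
\]
where $-1/12$ is the Casimir energy. We may therefore take $R=2\pi$, so that $r=2\pi m$, and vary $\mu$.

\subsection{Eigenfunctions at complex fields}
Formula \eqref{eq:K} makes sense for individual boundary values. We call $\phi$ \emph{admissible} if $\|\gamma\Im\phi\|_\infty<\pi/4$. Then $\Re V\ge0$ and $|K_L|\le|K^0_L|$. For an eigenfunction $\Psi$ with eigenvalue $E$ we always use the version
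\[
\Psi(\phi)=e^{LE}\int K_L(\phi,\psi)\Psi(\psi)\,d\nu(\psi),
\]
which does not depend on $L$, by the Markov property. It is holomorphic on bounded admissible functions, bounded on bounded sets of them, and continuous under bounded pointwise convergence. Summing over a real orthonormal eigenbasis, we have $K_L(\phi,\psi)=\sum e^{-LE}\Psi(\phi)\Psi(\psi)$ at all such data.

Under $\nu$, $\Psi(e^{-t|D|}\phi)$ tends to $\Psi(\phi)$ locally in measure as $t\to0$; here $|D|$ multiplies $\phi_n$ by $|n|$. Hence an eigenfunction which vanishes on all small smooth real fields, or on all small smooth imaginary fields, is zero.

\begin{lemma}\label{lem:taylor}
Let $\eta$ be a real random distribution whose law is invariant under rotations and under $\eta\to-\eta$. Suppose that $v_n=\mb E|\eta_n|^2\le\min(\e,1/|n|)$ and that $\mb Ee^{\langle h,\eta\rangle}\le e^{\mb E\langle h,\eta\rangle^2/2}$ for smooth $h\ge0$. Let $g(\eta)=e^{\langle h_1,\eta\rangle}\Psi(\psi+\eta)$, with $h_1,\psi$ smooth and $\psi$ admissible. Then $\partial_n\partial_{-n}g(0)=O(|n|^{-1-2b^2})$. As $\e\to0$, $\mb E|g(\eta)|^2$ is bounded and
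\[
\mb E\,g(\eta)=g(0)+\frac12\sum_nv_n\,\partial_n\partial_{-n}g(0)+O(\e^{1+2b^2}),
\]
locally uniformly in $\psi$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the Dirichlet field on $[0,\infty)\times\mb T$ and $\Phi_t$ its value at time $t$. Let $\phi^\sharp$ be harmonic on $[0,1]\times\mb T$ with boundary values $\phi,0$. Then
\[
\Psi(\phi)=e^E\,\mb E\Big[\frac{K^0_1(\phi,\Phi_1)}{K^0_1(0,\Phi_1)}\,e^{-V(\phi^\sharp)}\,\Psi(\Phi_1)\Big],
\]
and $\Psi(\Phi_1)$ is square integrable. The first claim follows from \eqref{eq:mom} and the bound $\int_0^1t^{2b^2}e^{-|n|t}dt=O(|n|^{-1-2b^2})$.

Now expand $g(s\eta)$ in $s\in[0,1]$. The terms of order one and three have mean zero. Put $X_j=\int|\eta^\sharp|^je^{\gamma|\eta^\sharp|}d(A_++A_-)$, so that $X_j\le X_4^{j/4}X_0^{1-j/4}$. The fourth derivative of the integrand is then at most $(X_4+\|\eta\|^4_{H^{-2}})|\Psi(\Phi_1)|$ times a variable bounded in $L^4$. The moments of $\|\eta\|^4_{H^{-2}}$ are of order $\e^2$. The variable $\eta^\sharp(t,x)$ is sub-Gaussian, with variance at most an absolute multiple of $\log(1+\e/t)$. So \eqref{eq:mom} gives
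\[
\|X_4\|_4\le C\int_0^1t^{2b^2}(1+\e/t)^{1/2}\log^2(1+\e/t)\,dt=O(\e^{1+2b^2}).\qedhere
\]
\end{proof}

For real smooth $\psi$, the Markov property and \eqref{eq:mom} give
\[
e^{-\e E}\Psi(\psi)=\mb E\,\Psi(e^{-\e|D|}\psi+\Phi_\e)+O(\e^{1+2b^2}).
\]
We apply the lemma to $\eta=\Phi_\e$, for which $v_n/\e\to1$, and continue analytically in $\psi$. We find that the potential drops out of the Schr\"odinger equation at smooth fields:
\begin{equation}\label{eq:schr}
(H_0\Psi)(\psi)=E\,\Psi(\psi)\qquad\text{for smooth admissible }\psi .
\end{equation}

\subsection{Boundary states}
Under $\nu_N$, let $M_\pm(dx)=e^{\pm b\phi_0}\,\wick{e^{\pm b(\phi-\phi_0)(x)}}\,dx$. Put
\[
q=e^{i\pi b^2}=e^{i\beta\delta},\qquad\kappa=\mu\sin\pi b^2,\qquad\alpha_0=\frac{\sqrt\kappa}{2\sin\pi b^2}.
\]
Let $\chi$ be a real smooth function with $\|\gamma\chi\|_{C^2}$ smaller than a suitable absolute constant. For $|\Im\theta|<\pi/4$ we define
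\begin{gather}
B_\chi(\theta)=\exp\Big(-\langle\chi',\phi\rangle-2\alpha_0\sum_\pm\int\cosh(\beta\theta\mp ib\chi)\,dM_\pm\Big),\label{eq:B}\\
F_\Psi(\theta;\chi)=\int\Psi\,B_\chi(\theta)\,d\nu_N.\notag
\end{gather}
We write $e^{-LH}B=\int K_L(\phi,\cdot)B(\phi)\,d\nu_N(\phi)$. By \eqref{eq:K0}, and because chaos masses have all negative moments, this integral converges in $L^2(\nu)$. So $F_\Psi$ is holomorphic in $\theta$. The number $(e^{-LH}B)(\psi)$ is the partition function of a cylinder with a Neumann end weighted by $B$ and a Dirichlet end with value $\psi$.

\begin{remark}\label{rem:lattice}
All these partition functions are limits of those of lattice ferromagnets. One replaces $\Phi$ by the discrete free field and the chaos measures by sums of Wick exponentials. For small $b$ these converge by the usual second moment computation, see \cite[Chap.~VIII]{Sim} and \cite{RV}. When the zero mode is integrated with Lebesgue measure, the convergence is dominated. Indeed, the integrands are bounded by functions of the zero mode which are log-concave, by Pr\'ekopa's theorem \cite{BL}. Log-concave functions converging to a positive integrable limit have uniform exponential tails.
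\end{remark}

\section{A Lee--Yang theorem}\label{sec:LY}
For complex $\theta$, or for $\chi\ne0$, the weight \eqref{eq:B} is not positive. The next lemma takes the place of positivity. On a finite connected graph consider
\[
\mc S(\phi)=\sum_{z\sim z'}J_{zz'}(\phi_z-\phi_{z'})^2+\sum_z(J_z\phi_z^2+j_z\phi_z)+\sum_a\alpha_ae^{g_a(\phi_{z_a}-i\eta_a)} .
\]
Here $J_{zz'}>0$, $J_z\ge0$, $\alpha_a\ge0$, $j_z\in\mb R$, $g_a\in\{\pm b,\pm\gamma\}$, and $\eta_a$ is real with $|\gamma\eta_a|\le\pi/8$. We assume that some $J_z$ is positive, or that both signs of $g_a$ occur with $\alpha_a>0$. Let $Z=\int e^{-\mc S}d\phi$, and let $\langle\cdot\rangle$ be the normalized complex average.

\begin{lemma}\label{lem:LY}
\begin{enumerate}[(a)]
\item $Z\ne0$.
\item $|Z|$ is a nonincreasing function of each $\alpha_a$.
\item $|\Im\langle\gamma\phi_z\rangle|\le\pi/8$ for every vertex $z$.
\end{enumerate}
\end{lemma}
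\begin{proof}
Let $g$ be real with $|g|\le\gamma$. Write $\overline Z\int e^{g\phi_z-\mc S}d\phi$ as an integral over two fields $U+V$ and $U-V$, and fix $U$. Apart from $e^{gV_z}$ and a positive constant, the integrand in $V$ is a product of factors
\[
e^{-J(V_x-V_y)^2},\qquad e^{-J\cosh b(V_x-V_y)},\qquad e^{-J\cosh\gamma(V_x-V_y)},\qquad J\ge0 .
\]
Here we have added external vertices, at which $V$ is frozen to $0$ or to $i\eta_a$.

Each factor is a completely monotone function of $w=\cosh\gamma(V_x-V_y)$ on $(-1,\infty)$. For the second this holds because $\cosh b(V_x-V_y)=\sqrt{(1+w)/2}$. For the first it holds because the derivative of $(\operatorname{arccosh}w)^2$ is $2\int_0^\infty(w+\cosh s)^{-1}ds$. By Bernstein's theorem the product is a positive mixture of functions
\begin{equation}\label{eq:mix}
\exp\Big(-\sum_{x,y}W_{xy}\cosh\gamma(V_x-V_y)\Big),\qquad W_{xy}\ge0 .
\end{equation}
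This class of mixtures is stable under integration of an internal vertex, since
\begin{gather*}
\gamma\int_{\mb R}e^{-\sum_yW_y\cosh\gamma(V-V_y)}dV=\int_0^\infty e^{-s-\varrho^2/4s}\frac{ds}s,\\
\varrho^2=\sum_{y,y'}W_yW_{y'}\cosh\gamma(V_y-V_{y'}).
\end{gather*}
Fubini's theorem applies at each step. Indeed $\Re\cosh\gamma(V_x-V_y)\ge\frac12\cosh\gamma\Re(V_x-V_y)$. So the absolute integral is dominated by the original one with all $\eta_a=0$ and all $W$ multiplied by a positive constant, and this is finite.

We integrate all internal vertices except $z$. The factors of \eqref{eq:mix} joining two external vertices are positive. The last integral is
\[
\gamma\int_{\mb R}e^{gV-\sum_yW_y\cosh\gamma(V-V_y)}dV=2K_{g/\gamma}(|w|)\,e^{i(g/\gamma)\arg w},\qquad w=\sum_yW_ye^{\gamma V_y},
\]
where $K_{g/\gamma}>0$ is the Bessel function and $|\arg w|\le\pi/8$. Taking $g=0$ gives (a). In general we obtain $|\arg\langle e^{g\phi_z}\rangle|\le\pi|g|/8\gamma$, and $g\to0$ gives (c). Finally,
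\[
\partial_{\alpha_a}\log|Z|=-\Re\big(e^{-ig_a\eta_a}\langle e^{g_a\phi_{z_a}}\rangle\big)\le0.\qedhere
\]
\end{proof}

By Remark \ref{rem:lattice} and Hurwitz's theorem, the lemma applies to our continuum partition functions.

\section{Transfer operators and the \texorpdfstring{$TQ$}{TQ}-relation}\label{sec:T}
Here we construct the conserved quantities of the model. They act on eigenfunctions by imaginary, piecewise constant shifts of the field.

Let $\sigma:\mb T\to\{\pm1\}$ have jumps at $0\le x_1<\dots<x_{2n}<2\pi$, and put $s_j=\sigma(x_j+0)$. The symbol $\int d\sigma$ stands for the sum over $n\ge0$ and over $\sigma(0)=\pm1$, together with the Lebesgue integral over the $x_j$. Let $\tilde\xi$ be the conjugate function of $\xi$, with mean zero and $\tilde\xi'=|D|\xi$. Put
\[
\lambda_\pm=\mp i\sqrt\kappa\,e^{\pm\beta\theta},\qquad
\mc C(\sigma)=\prod_{i<j}\Big|2\sin\frac{x_i-x_j}2\Big|^{-2b^2s_is_j},
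\]
and define
\begin{equation}\label{eq:T}
(T(\theta)\Psi)(\xi)=\int d\sigma\;\mc C(\sigma)\prod_{j=1}^{2n}\Big(\sum_{e=\pm}\lambda_{es_j}e^{b(e\xi+is_j\tilde\xi)(x_j)}\Big)\Psi(\xi+i\pi b\sigma).
\end{equation}

We group the jumps into $n$ consecutive pairs, in either of the two possible ways. The pairs bound disjoint arcs, of lengths $g_1,\dots,g_n$. Let $\widetilde G$ be an even function on $\mb T\setminus\{0\}$ with $\widetilde G''\ge-C$. The interaction of two pairs equals $-\iint\widetilde G''(x-y)$ over the two arcs. Hence
\begin{equation}\label{eq:dipole}
\sum_{i<j}s_is_j\widetilde G(x_i-x_j)\le C'-\sum_{l=1}^n\widetilde G(g_l).
\end{equation}
In particular $\mc C(\sigma)\le C\prod g_l^{2b^2}$. By Dirichlet's integral, the $n$-th term of \eqref{eq:T} is at most $C^{n}e^{2\beta n|\Re\theta|}/\Gamma(2\beta n)$ for $n\geq1$. So \eqref{eq:T} is entire in $\theta$, has period $i\pi/\beta=i(\pi-\delta)$, and is bounded by $\exp(Ce^{|\Re\theta|})$.

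\begin{theorem}\label{thm:T}
The operators $T(\theta)$ preserve each eigenspace of $H$. They commute with each other and with $P$, and they are self-adjoint for $\Im\theta=(\pi-\delta)/2$. For every eigenfunction $\Psi$ and $|\Im\theta|\le\delta$,
\begin{equation}\label{eq:TQ}
F_{\Psi}(\theta+i\delta;\chi)+F_{\Psi}(\theta-i\delta;\chi)=F_{T(\theta)\Psi}(\theta;\chi).
\end{equation}
\end{theorem}

To prove it we insert a defect along a circle $\{t=\tau\}$ and move it from one end of the cylinder to the other.

\subsection{The defect}
Let $1\le L\le2$. At $t=L$ we impose the Dirichlet value $\psi$. At $t=0$ we impose either a Dirichlet value $\xi$ (case D) or the weight $B_\chi(\theta)$ with $|\Im\theta|\le\delta$ (case N). For the moment $\xi,\psi$ are real, smooth and small, and $|\lambda_\pm|\le2\sqrt\kappa$.

The partition function is a Gaussian constant $Z^0$ times $\mb Ee^{-\mc V(f)}$. Here $f$ is the real harmonic function with the given data, and $\partial_tf=\chi'$ at a Neumann end. We may assume $|\gamma f|\le1$. The functional $\mc V(f)$ is $V(f)$ in case D. In case N it also contains the two chaos terms of \eqref{eq:B}, evaluated on $\Phi+f$.

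Given $0<\tau<L$, a configuration $\sigma$ and signs $e_1,\dots,e_{2n}$, put $w_j=\tau+ix_j$, $c_j=e_js_j$ and
\[
\Lambda\phi=\frac{ib}2\int\sigma(y)\,\partial_t\phi(\tau,y)\,dy+b\sum_je_j\phi(w_j).
\]
Let $u(z)=\Lambda G(z,\cdot)=i\pi bh(z)+b\sum e_jG(z,w_j)$. The double layer potential $h$ is bounded by an absolute constant, and it jumps by $\sigma$ as $t$ increases through $\tau$. We define
\begin{gather}
\Gamma=\prod_{i<j}\Big|2\sin\frac{x_i-x_j}2\Big|^{-b^2(e_ie_j+s_is_j)}e^{\Lambda f+\frac12(\Lambda\otimes\Lambda)G^\reg},\qquad
\rho=\Gamma\;\mb E\,e^{-\mc V(f+u)},\label{eq:rho}\\
\mc Z(\tau)=\int d\sigma\sum_{e}\rho\prod_j\lambda_{c_j}=\sum_{n\ge0}\mc Z_n(\tau).\notag
\end{gather}

Let $\widetilde G$ be the restriction to the circle of the Green function with Dirichlet and Neumann conditions exchanged, without its zero mode. Expanding in Fourier modes and using $\sigma'=2\sum s_j\delta_{x_j}$, we find
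\begin{equation}\label{eq:Gamma}
\begin{gathered}
\Gamma=\mc C_\tau\exp\Big(\Lambda f+b^2\sum_{i<j}e_ie_jG(w_i,w_j)+i\pi b^2\sum_je_jh^\reg(w_j)\Big),\\
\mc C_\tau=\exp\Big(b^2\sum_{i<j}s_is_j\widetilde G(x_i-x_j)+nb^2\varrho_\tau+\frac{\pi^2b^2\sigma_0^2}{2L}\,\mathbf 1_{\rm D}\Big).
\end{gathered}
\end{equation}
Here $h^\reg$ is the contribution of $G^\reg$ to $h$, and $\sigma_0$ is the mean of $\sigma$. The number $\varrho_\tau$ is the diagonal value of $G+\widetilde G-2G^0$. It is bounded, because for $k\neq0$ the $k$-th Fourier coefficient of $G+\widetilde G$ on the circle is $\coth(kL)/k$ in case D and $\tanh(kL)/k$ in case N.

Let $d$ be the distance from the circle to the nearer end. Put $\varsigma=1$ if that end is Neumann and $\varsigma=-1$ otherwise. Near $x=0$, the function $\widetilde G(x)$ is $-\log|x|+\varsigma\log|x+2id|$ up to a uniformly smooth term. So \eqref{eq:dipole} applies, and
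\[
\mc C_\tau\le C^{n+1}\prod_l\omega(g_l),\qquad\omega(g)=g^{b^2}(g+d)^{-\varsigma b^2}.
\]
Let $M^\tau_\pm=\wick{e^{\pm b\Phi(\tau,x)}}\,dx$ and $M^\tau=M_+^\tau+M_-^\tau$, and let $A$ be the total mass of $A_++A_-$. The phases in $\mc V(f+i\pi bh)$ are small. So Girsanov's formula gives, with $C$ absolute,
\begin{equation}\label{eq:major}
\sum_e\Big|\rho\prod_j\lambda_{c_j}\Big|\,dx_1\cdots dx_{2n}\le C^{n+1}\prod_l\kappa\,\omega(g_l)\;\mb E\Big[e^{-\mu A/C}\prod_jM^\tau(dx_j)\Big].
\end{equation}
The measure $M^\tau$ has only finitely many moments, so the damping factor is essential. We use it through the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:tree}
There are a random integer $\mc N$ and a random function $0<\mathsf w\le C\sqrt\kappa$ on $\mb T$ such that $\int\mathsf w\,dM^\tau\le\mc N$ and
\[
\prod_l\kappa\,\omega(y_l-x_l)\le e^{\mc N}\prod_l\mathsf w(x_l)\mathsf w(y_l)
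\]
for every family of disjoint arcs $[x_l,y_l]$. For each $a\geq1$ there is $b(a)>0$ such that $\sup_\tau\mb E\,e^{a\mc N-\mu A/a}<\infty$ for all $b<b(a)$ and all $\mu$.
\end{lemma}

Integrating the ordered points in \eqref{eq:major} produces at most $e^{\mc N}\mc N^{2n}/(2n)!$. Hence $\sum2^n|\mc Z_n(\tau)|$ is bounded uniformly in $\tau$. By the Cauchy--Schwarz inequality the same holds after the insertion of any random factor bounded in $L^2$. In particular, configurations with two points at distance at most $\eta$ contribute at most $C\|\sum_IM^\tau(I)^2\|_2$, where $I$ runs over $O(1/\eta)$ arcs of length $2\eta$. This tends to $0$ with $\eta$, uniformly in $\tau$.

\begin{proposition}\label{prop:cons}
The function $\mc Z(\tau)$ is constant.
\end{proposition}
\begin{proof}
Let $\mc D=\partial_\tau-i\sum_jc_j\partial_{x_j}$. For a function $\phi$ harmonic near the circle,
\[
\partial_\tau(\Lambda\phi)=b\sum_j(is_j\partial_x\phi+e_j\partial_t\phi)(w_j),\qquad
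\partial_{x_j}(\Lambda\phi)=b(e_j\partial_x\phi-is_j\partial_t\phi)(w_j).
\]
So $\mc D(\Lambda\phi)=0$. The product in \eqref{eq:rho} only couples points with $c_i=c_j$. Hence $\mc D\Gamma=0$, and $\mc Du(z)=0$ for $z$ off the circle.

When the $x_j$ are distinct, the variable $\mc V(f+u)$ is a $C^1$ function of $(\tau,x)$ in mean square. To see this, split the integral over $t$ at $\tau$ and use \eqref{eq:mom}. The derivatives of $e^{\pm\gamma u}$ have norm $O(|t-\tau|^{-1/2-2b^2})$ in $L^2(\mb T)$, which is integrable in $t$.

Thus only the jump of $u$ contributes to $\mc D\rho$. The limits of $u$ at $t=\tau\pm0$ have the form $u^\circ\pm i\pi b\sigma/2$. Since $\kappa=\mu\sin\pi b^2$, we get
\[
\mc D\rho=2i\kappa\sum_{e=\pm}\int e\,\sigma(y)\rho_e(y)\,dy,\qquad
\rho_e(y)\,dy=\Gamma\,e^{e\gamma(f+u^\circ)(\tau,y)}\,\mb E\big[A^\tau_e(dy)\,e^{-\mc V(f+u)}\big].
\]
Let $J_n(\tau)$ be obtained from $\mc Z_n(\tau)$ by replacing $\rho$ with $\mc D\rho$. The remark after Lemma \ref{lem:tree}, with the factor $A^\tau_\pm(\mb T)$, shows that $J_n\to0$ locally uniformly in $\tau$. It therefore suffices to prove
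\begin{equation}\label{eq:tele}
\mc Z_n'=J_n-J_{n-1},\qquad J_{-1}=0 .
\end{equation}

Insert in $\mc Z_n$ the cutoff $\prod_j\zeta((x_{j+1}-x_j)/\e)$, with cyclic indices. Here $\zeta$ is smooth and nondecreasing, vanishes near $0$, and equals $1$ on $[1,\infty)$. Write $\partial_\tau=\mc D+i\sum c_j\partial_{x_j}$ and integrate by parts. The first part tends to $J_n$. The second is a sum of integrals of $\rho$ against $i(c_j-c_{j+1})\e^{-1}\zeta'((x_{j+1}-x_j)/\e)$ and the remaining cutoffs.

Only terms with $c_j\ne c_{j+1}$ survive. For these $e_j=e_{j+1}=e$, and the two points do not interact in the product in \eqref{eq:rho}. As they merge at $y$, the weight $\rho$ tends to the weight $\rho_e(y)$ of the configuration without them. In that configuration $\sigma(y)=-s_j$. So
\[
i(c_j-c_{j+1})\lambda_+\lambda_-=-2i\kappa\,e\,\sigma(y),
\]
and the limit is $-J_{n-1}$.

It remains to justify this limit. The convergence is uniform when all other gaps exceed $\eta$. On the complement we use \eqref{eq:major} with a pairing containing $(x_j,x_{j+1})$, and apply Lemma \ref{lem:tree} to the other pairs. The distinguished pair produces the measure
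\[
N_\e(dx)=M^\tau(dx)\int\e^{-1}\zeta'\Big(\frac{y-x}\e\Big)\omega(y-x)\,M^\tau(dy).
\]
In the moment formula for $N_\e$, the factor $\omega$ cancels the singularity $|x-y|^{-b^2}$ inside each pair. Hence $\|(N_\e+M^\tau)(I)\|_8\le C|I|^{3/4}$ for $|I|\ge\e$, locally uniformly in $\tau$. The complement thus contributes $O(\eta^{1/2})$, uniformly in $\e\le\eta$. This proves \eqref{eq:tele}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:T}}
By the uniform bounds above, the limits of $\mc Z$ at the two ends can be computed term by term, at distinct points $x_j$. In these limits $h^\reg(w_j)\to0$. Indeed, up to a vanishing error it is $\pm\frac12(e^{-2d|D|}\sigma)(x_j)$, and $x_j$ is a jump of $\sigma$.

\emph{A Dirichlet end.} Let $\tau\to0$ in case D. Then $G(\cdot,w_j)\to0$, and $h$ tends to the harmonic function with boundary values $\sigma,0$. From \eqref{eq:Gamma} and \eqref{eq:K0},
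\[
\mc C_\tau\,e^{\frac{ib}2\int\sigma\partial_tf}\longrightarrow
\mc C(\sigma)\,\frac{K^0_L(\xi+i\pi b\sigma,\psi)}{K^0_L(\xi,\psi)}\,e^{ib\sum s_j\tilde\xi(x_j)} .
\]
So $Z^0\mc Z(0+)=(TK_L(\cdot,\psi))(\xi)$. In the same way, in both cases, $Z^0\mc Z(L-)$ is obtained by applying $T^\flat$ to the partition function in the variable $\psi$. Here $T^\flat$ is \eqref{eq:T} with the explicit $i$'s replaced by $-i$.

\emph{A Neumann end.} Let $\tau\to0$ in case N. Then $h\to0$ in the interior and $h\to-\sigma$ at $t=0$. The factor $\mc C_\tau$ tends to $\prod_je^{b^2\varrho/2}$, where $\varrho$ is the diagonal value of $G-2G^0$ on the boundary. This is the normalization of $M_\pm$. Also $\frac{ib}2\int\sigma\chi'=-ib\sum s_j\chi(x_j)$.

Put $\alpha_\pm=2\alpha_0\cosh(\beta\theta\mp ib\chi)$. By Girsanov's formula, the limit replaces the factor $\exp(-\sum\int\alpha_\pm dM_\pm)$ of \eqref{eq:B} with the Dyson series for the trace of the ordered exponential of
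\[
\begin{pmatrix}-q^{-1}\alpha_+&\lambda_+e^{-ib\chi}\\ \lambda_-e^{ib\chi}&-q\alpha_+\end{pmatrix}dM_++
\begin{pmatrix}-q\alpha_-&\lambda_-e^{-ib\chi}\\ \lambda_+e^{ib\chi}&-q^{-1}\alpha_-\end{pmatrix}dM_- .
\]
As in \cite{PG}, this system is triangular. Since $\lambda_\pm=\mp(q-q^{-1})\alpha_0e^{\pm\beta\theta}$, the vector $(1,1)^t$ is an eigenvector of both matrices, with eigenvalues $-\alpha_\pm(\theta+i\delta)$. The other eigenvalues are $-\alpha_\pm(\theta-i\delta)$.

Proposition \ref{prop:cons} now gives
\begin{gather}
(TK_L(\cdot,\psi))(\xi)=(T^\flat K_L(\xi,\cdot))(\psi),\label{eq:DD}\\
e^{-LH}\big(B_\chi(\theta+i\delta)+B_\chi(\theta-i\delta)\big)(\psi)=\big(T^\flat e^{-LH}B_\chi(\theta)\big)(\psi).\label{eq:ND}
\end{gather}
Analytic continuation removes the restrictions on $\Re\theta$, $\xi$ and $\psi$. Both sides are absolutely convergent Dirichlet series in $L$. So the identities hold for all $L\geq1$, and for each eigenvalue separately.

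Let $\Psi_a$ be a real orthonormal basis of an eigenspace. These functions are linearly independent on smooth fields. So \eqref{eq:DD} says that $T\Psi_c=\sum_at_{ac}\Psi_a$ and $T^\flat\Psi_a=\sum_ct_{ac}\Psi_c$, with the same matrix $t$. On the line $\Im\theta=(\pi-\delta)/2$ the $\lambda_\pm$ are real and $T^\flat\Psi_a=\overline{T\Psi_a}$, so $t$ is Hermitian. Equation \eqref{eq:ND} gives \eqref{eq:TQ}. It is clear that $T$ commutes with rotations.

\emph{Commutativity.} We have $\tilde\sigma(x)=\frac2\pi\sum s_j\log|2\sin\frac{x-x_j}2|$. Since the signs alternate, $e^{\pi b^2|\tilde\sigma(x)|}\le C\dist(x,\{x_j\})^{-4b^2}$, and the integral of this bound is $O(n^{4b^2})$. So, by smoothing $\sigma$ and dominated convergence, \eqref{eq:T} may be used at the field $\xi+i\pi b\sigma$. The resulting double series for $T(\theta)T(\theta')\Psi$ converges absolutely.

Its terms are indexed by pairs $\sigma,\sigma'$. Each jump $(x',e')$ of $\sigma'$ carries an extra factor $q^{e'\sigma(x')}$. Apart from these factors and the $\lambda$'s, a term depends only on $\sigma+\sigma'$ and on the signs $e$ at its jumps. The sum of the coefficients of the terms with given such data is the trace, over a subspace of $\mb C^2\otimes\mb C^2$ of fixed total spin, of a word in the operators
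\[
X_{e,s}=\lambda_{es}(\theta)\,\sigma^s\otimes1+\lambda_{es}(\theta')\,q^{e\sigma^z}\otimes\sigma^s .
\]
Put $z=e^{\beta(\theta-\theta')}$. Let $\check R$ fix $|{+}{+}\rangle$ and $|{-}{-}\rangle$, and multiply $|{+}{-}\rangle\pm|{-}{+}\rangle$ by $(q\pm z)/(qz\pm1)$. This is the six-vertex $R$-matrix. A check on the four basis vectors shows that conjugation by $\check R$ exchanges $\theta$ and $\theta'$ in every $X_{e,s}$. Hence $T(\theta)$ and $T(\theta')$ commute. \qed

\section{The conformal limit and the ODE/IM correspondence}\label{sec:ODE}
The behaviour of $F_\Psi$ for large $\theta$ is governed by the boundary partition function
\[
Z(\alpha,p)=\int e^{p\phi_0-\alpha M_+(\mb T)-\alpha M_-(\mb T)}\,d\nu_N .
\]
It was predicted in \cite{FL,Luk07} that $Z$ is the spectral determinant of the generalized Mathieu equation of \cite{ZamM}. We give a proof, adapting the uniqueness argument of \cite{BLZ01}.

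\subsection{The spectral determinant}
Consider the equation
\begin{equation}\label{eq:ODE}
-\psi''+\Big(e^{y/b}+\lambda e^{-by}+\frac{p^2}4\Big)\psi=0,\qquad\lambda=e^{2\beta\theta},
\end{equation}
and its subdominant solutions at $y\to\pm\infty$,
\[
\psi_+\sim e^{-y/4b}\exp(-2be^{y/2b}),\qquad
\psi_-\sim\lambda^{-1/4}e^{by/4}\exp\big(-\tfrac2b\lambda^{1/2}e^{-by/2}\big).
\]
We refer to \cite{Olv} for the asymptotic theory. The solution $\psi_+$ is entire in $(y,\lambda,p^2)$, and its asymptotics hold for $|\Im y|<3\pi b$. Let $D(\theta,p)=\frac12(\psi_+\psi_-'-\psi_+'\psi_-)$. For real $p$ and $|\Im\theta|<\pi/4$ it does not vanish. To see this, shift $y$ by $2b\theta$, which turns the potential into $e^{2\theta}U+p^2/4$ with $U=e^{y/b}+e^{-by}$, then multiply by $\bar\psi$ and integrate.

The substitutions $(y,\theta)\to(y\pm2\pi ib,\theta\pm i\delta)$ preserve \eqref{eq:ODE} and $\psi_-$. They send $\psi_+$ to two solutions with opposite dominant parts. The sum of these is $\mathsf t(\lambda,p)\psi_+$, with $\mathsf t$ entire in $(\lambda,p^2)$. Therefore
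\begin{equation}\label{eq:TD}
D(\theta+i\delta,p)+D(\theta-i\delta,p)=\mathsf t(\lambda,p)D(\theta,p).
\end{equation}

As $\Re\theta\to+\infty$ with $|\Im\theta|\le2\delta$, the Liouville--Green expansion gives, locally uniformly in $p\in\mb C$,
\begin{equation}\label{eq:WKB}
\log D=-I_0e^\theta+\frac{I_1}4\Big(\frac{p^2}2+\frac1{12}\Big)e^{-\theta}+O(e^{-2\theta}).
\end{equation}
Here $-I_0$ is the finite part of $\int U^{1/2}dy$, and $I_1=\int U^{-1/2}dy$. The second coefficient is
\[
\frac12\int\Big(\frac{p^2}4+\frac{U''}{4U}-\frac{5U'^2}{16U^2}\Big)U^{-1/2}dy,
\]
which we have simplified by integrating by parts and using $U''=(b^{-1}-b)U'+U$. Euler's integral gives
\[
I_1=\frac{b}{\beta\sqrt\pi}\,\Gamma\Big(\frac1{2\beta}\Big)\Gamma\Big(\frac{b^2}{2\beta}\Big),\qquad I_0I_1=\frac{4\pi}{\sin\delta}.
\]
As $\Re\theta\to-\infty$, one of the two exponentials in $e^{2\theta}U$ tends to zero in $L^1$ on each half-line. So $\psi_\pm$ are approximated there by Bessel functions of orders $bp$ and $p/b$. Computing the Wronskian at the origin, we get for $p>0$
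\begin{equation}\label{eq:small}
D\sim\frac p{2\pi}\,\Gamma(bp)\Gamma(p/b)\,b^{p/b-bp}e^{-p\beta\theta/b}.
\end{equation}

\subsection{The boundary partition function}
Define $\theta_*$ by $e^{2\beta\theta_*}=\kappa\,\Gamma(1+b^2)^2b^{-2\beta}$. Then \eqref{eq:mass} reads $m=8e^{\theta_*}/I_1$.

\begin{proposition}\label{prop:ODE}
We have $Z(\alpha_0e^{\beta\theta},p)=2\pi D(\theta+\theta_*,p)$. Consequently, as $\Re\theta\to+\infty$ with $|\Im\theta|\le2\delta$,
\begin{equation}\label{eq:Zasy}
\log\frac{Z(\alpha_0e^{\beta\theta},p)}{2\pi}=-\frac{r\,e^\theta}{4\sin\delta}+\frac2m\Big(\frac{p^2}2+\frac1{12}\Big)e^{-\theta}+O(e^{-2\theta}).
\end{equation}
\end{proposition}
\begin{proof}
Put $\ell=bp$. In \eqref{eq:ND} take $\chi=0$ and $\psi=pL$. Let $\mu\to0$ with $\alpha=\alpha_0e^{\beta\theta}$ fixed, so that $\lambda_+$ is fixed and $\lambda_-\to0$. Then let $L\to\infty$. We obtain
\begin{equation}\label{eq:TZ}
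Z(q\alpha,p)+Z(q^{-1}\alpha,p)=\hat{\mathsf t}\,Z(\alpha,p),\qquad
\hat{\mathsf t}=\int d\sigma\,\mc C(\sigma)\lambda_+^{2n}e^{i\pi\ell\sigma_0}.
\end{equation}
We regard $\hat{\mathsf t}$ as a power series in $\lambda=e^{2\beta(\theta+\theta_*)}$, and first show that $\hat{\mathsf t}=\mathsf t$.

Equation \eqref{eq:ODE} has a solution which is a formal series in $\lambda$,
\[
\sum_{k,n\ge0}\frac{d_{k,n}\,\lambda^n\,b^{2(k-nb^2)}\,e^{(\ell/2+k-nb^2)y/b}}{\Gamma(k+1-nb^2)\Gamma(k+1-nb^2+\ell)},\qquad d_{k,0}=1 .
\]
Solving the recursion for $d_{k,n}$, we find that $a_n=\lim_kd_{k,n}$ is the following sum, which also appears in \cite{FLS}:
\[
a_n=b^{2\beta n}\sum_{0\le k_1\le\dots\le k_n}\ \prod_{j=1}^n
\frac{\Gamma(k_j-jb^2)\,\Gamma(k_j-jb^2+\ell)}{\Gamma(k_j-jb^2+\beta)\,\Gamma(k_j-jb^2+\beta+\ell)} .
\]
As $y\to+\infty$, the coefficient of $\lambda^n$ in this solution is asymptotic to $a_n$ times that of $\lambda^0$. So its Wronskian with $\psi_+$ is proportional to $a(\lambda)=\sum a_n\lambda^n$. The two substitutions multiply the solution by $e^{\pm i\pi\ell}$. Hence $\mathsf t\,a(\lambda)=e^{-i\pi\ell}a(q^2\lambda)+e^{i\pi\ell}a(q^{-2}\lambda)$, that is $\mathsf t_0=2\cos\pi\ell$ and
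\begin{equation}\label{eq:rec}
\mathsf t_n=4\sin(\pi nb^2)\sin\big(\pi(\ell-nb^2)\big)\,a_n-\sum_{0<j<n}\mathsf t_ja_{n-j}.
\end{equation}
Gauss's formula for $a_1$, and the Fourier transform of $(2\sin\frac x2)^{2b^2}$ on $[0,2\pi]$, give
\[
\mathsf t_1=\hat{\mathsf t}_1=-\frac{4\pi^2b^{2\beta}\,\Gamma(1+2b^2)}{\Gamma(\beta)^2\,\Gamma(\beta+\ell)\Gamma(\beta-\ell)} .
\]

We continue by induction on $n\ge2$. Both $\mathsf t_n$ and $\hat{\mathsf t}_n$ are analytic in $b$, so we may take $b$ small depending on $n$. Let $X_\pm$ be the total masses of $M_\pm$ at $\phi_0=0$. Expanding $e^{-\alpha M_-(\mb T)}$ gives, for large $p$ and $\alpha\to0$,
\begin{equation}\label{eq:Zsmall}
b\,\alpha^{p/b}Z(\alpha,p)=\sum_{j\le n}\frac{(-\alpha^2)^j}{j!}\,\Gamma(p/b-j)\,\mb E\big[X_+^{-p/b}(X_+X_-)^j\big]+O(\alpha^{2n+2}).
\end{equation}
The Fyodorov--Bouchaud formula, proved in \cite{Rem}, states that
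\[
\mb EX_+^{-p/b}=\Gamma(1+\ell)\big(\Gamma(1-b^2)/2\pi\big)^{p/b}.
\]
Divide \eqref{eq:Zsmall} by its leading term and write the result as $\sum\hat a_j\lambda^j$. By \eqref{eq:TZ}, the coefficients $\hat a_j,\hat{\mathsf t}_j$ also satisfy \eqref{eq:rec}.

Both $a_n$ and $\hat a_n$ are holomorphic for $\Re\ell>nb^2$, and both are $O(\ell^{-n})$ as $\ell\to+\infty$. For $\hat a_n$ we use Harg\'e's inequality \cite{Har}: a centred log-concave tilt of a Gaussian measure does not increase the mean of a convex function. Here the tilt is $X_+^{-p/b}$, which is centred by rotation invariance, and the function is $(X_+X_-)^n$.

By the induction hypothesis, $\Delta=\mathsf t_n-\hat{\mathsf t}_n$ is a multiple of $\sin(\pi(\ell-nb^2))(a_n-\hat a_n)$. It is even and entire in $\ell$, and it vanishes at $\pm(nb^2+j)$ for $j\ge1$. By \eqref{eq:TZ} and \eqref{eq:rec} it is bounded by a polynomial times $e^{\pi|\Im\ell|}$. So $\Delta\cdot\Gamma(1+nb^2+\ell)\Gamma(1+nb^2-\ell)$ is a polynomial. It is $O(\ell^{1+2nb^2-n})$ along $nb^2+\frac12+\mb N$, hence it is zero. This proves $\hat{\mathsf t}=\mathsf t$.

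Now let $0<p<1$. The functions $Z(\alpha_0e^{\beta\theta},p)$ and $D(\theta+\theta_*,p)$ solve the same difference equation. So their Casoratian has period $i\delta$, and is a function of $\zeta=e^{2\pi\theta/\delta}$. It tends to $0$ as $\zeta\to\infty$, and it is $O(|\zeta|^{-bp})$ as $\zeta\to0$. Hence it vanishes, and $Z/D$ is a holomorphic function of $\zeta\in\mb C^*$.

The leading term of \eqref{eq:Zsmall} is valid for all $p>0$. Together with \eqref{eq:small}, it shows that $Z/D\to2\pi$ as $\zeta\to0$. By \eqref{eq:WKB}, $Z/D$ has order at most $\delta/2\pi<1$. By Lemma \ref{lem:LY}(a) it has no zeros. So it is constant. The identity extends to all $p$ by analyticity.
\end{proof}

\section{The \texorpdfstring{$Q$}{Q}-system}\label{sec:Q}
We now determine the asymptotics of $F_\Psi$. From them we deduce the quantum Wronskian relation and the formula for the energy. Put $S(\theta)=r\cosh\theta/(2\sin\delta)$ and $c(\chi)=\exp\frac12\sum|n||\chi_n|^2$.

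\subsection{Asymptotic analysis}
Let $\theta\to+\infty$ be real and $\alpha=\alpha_0e^{\beta\theta}$. Let $\langle\cdot\rangle_\alpha$ be the probability measure with partition function $Z(\alpha,0)$, and put $v_n=\langle|\phi_n|^2\rangle_\alpha$. By \eqref{eq:Zasy},
\[
\e:=v_0\sim\frac2m\,e^{-\theta},\qquad\big\langle(\alpha M_\pm(\mb T))^2\big\rangle_\alpha=O(e^{2\theta}).
\]
This measure is a limit of even ferromagnets whose single site potentials have a convex derivative on $[0,\infty)$. So the first Griffiths inequality and the GHS inequality hold \cite{Sim,EMN}. The former gives $v_n\le\e$. The latter gives the sub-Gaussian bound required in Lemma \ref{lem:taylor}. Together they give, for real $h$,
\begin{equation}\label{eq:subG}
\big\langle e^{\langle h,\phi\rangle}\big\rangle_\alpha\le\big\langle e^{\|h\|_\infty\phi_0}\big\rangle_\alpha\le e^{\e\|h\|_\infty^2/2}.
\end{equation}
The Brascamp--Lieb inequality \cite{BL} gives $v_n\le1/|n|$.

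Put $\psi=i\chi$ and shift $\phi\to\phi+\psi$ in the definition of $F_\Psi$. For real $\psi$ this is the Cameron--Martin formula, and both sides are holomorphic in $\psi$. We get
\begin{equation}\label{eq:shift}
F_\Psi(\theta;\chi)=c(\chi)Z(\alpha,0)\Big\langle e^{-2\sum_{n>0}n\psi_n\phi_{-n}}\,\Psi(\psi+\phi)\,e^{-X}\Big\rangle_\alpha ,
\end{equation}
where $X=\alpha e^{-2\beta\theta}\sum_\pm\int e^{\pm2b\psi}dM_\pm$. We have $\Re X\ge0$ and $\|X\|_2=O(\e^{1+2b^2})$. So Lemma \ref{lem:taylor} yields
\begin{equation}\label{eq:first}
\frac{F_\Psi(\theta;\chi)}{c(\chi)Z(\alpha,0)}=\Big(1+\frac12\sum_nv_n\partial_n\partial_{-n}-2\sum_{n>0}nv_n\psi_n\partial_n\Big)\Psi(\psi)+o(\e).
\end{equation}
The case $\theta\to-\infty$ follows by reflecting the circle. In it $\psi$ is replaced by $-\psi$, and the positive modes by the negative ones.

\begin{proposition}\label{prop:asy}
As $\Re\theta\to\pm\infty$, $e^{S(\theta)}F_\Psi(\theta;\chi)$ tends to $2\pi c(\chi)\Psi(\pm i\chi)$, uniformly for $|\Im\theta|\le\delta$.
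\end{proposition}
\begin{proof}
Let $\theta=x+iy$, with $x$ large and positive and $|y|<2\delta$. Let $B^0$ be obtained from $B=B_\chi(\theta)$ by deleting the terms containing $e^{-\beta\theta}$. The number $\|e^{-H}B\|^2$ is the partition function of a cylinder whose two ends are weighted by $B$ and $\overline B$. So Lemma \ref{lem:LY}(b) gives
\begin{equation}\label{eq:contr}
|F_\Psi(\theta;\chi)|\le C\|e^{-H}B\|\le C\|e^{-H_0}B^0\|.
\end{equation}
Put $\mc U(\theta)=(e^{-H_0}B^0)(0)$, which is not zero by Lemma \ref{lem:LY}(a). By \eqref{eq:K0},
\[
(e^{-H_0}B^0)(\xi)=\mc U(\theta)\,\frac{K^0_1(0,\xi)}{K^0_1(0,0)}\,\big\langle e^{\langle h_\xi,\phi\rangle}\big\rangle,\qquad
h_\xi=\frac{|D|}{\sinh|D|}\,\xi .
\]
The average refers to the complex measure $K_1^0(\phi,0)B^0d\nu_N$, whose couplings are $\alpha e^{i(\beta y\mp b\chi)}$ with $\alpha=\alpha_0e^{\beta x}$.

Replace these couplings by $\alpha e^{iz(\beta y\mp b\chi)}$, where $|z|<2$. Apply Lemma \ref{lem:LY}(c) with the additional linear terms $s\langle h_\xi,\phi\rangle$, and integrate over $0\le s\le1$. It follows that the average has a logarithm which is holomorphic in $z$, with imaginary part bounded by $C\|h_\xi\|_\infty$. By the Borel--Carath\'eodory inequality, the values of this logarithm at $z=1$ and $z=0$ differ by at most $C\|h_\xi\|_\infty$.

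At $z=0$ the measure is proportional to $K_1^0(\phi,0)e^{-\langle\chi',\phi\rangle}$ times $\langle\cdot\rangle_\alpha$. The mean of this density tends to $K^0_1(0,0)$ as $x\to\infty$. So \eqref{eq:subG} gives
\[
|(e^{-H_0}B^0)(\xi)|\le C\,|\mc U(\theta)|\,K^0_1(0,\xi)\,e^{C\|h_\xi\|_\infty+\e\|h_\xi\|^2_\infty}.
\]
For small $\e$ the function of $\xi$ on the right is bounded in $L^1(\nu)\cap L^2(\nu)$. Moreover,
\[
\int e^{-H_0}B^0\,d\nu=\int B^0\,d\nu_N=c(\chi)Z(\alpha_0e^{\beta\theta},0),
\]
by the shift used in \eqref{eq:shift} and rotation invariance.

With \eqref{eq:contr}, this shows that $F_\Psi/\mc U$ and $Z/\mc U$ are bounded holomorphic functions on a half-strip. By \eqref{eq:first}, and the same shift in $\mc U$, both have limits along the real axis, and the second limit is not zero. By Vitali's theorem they converge uniformly for $|y|\le\delta$. We conclude by \eqref{eq:Zasy}.
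\end{proof}

\subsection{The quantum Wronskian and the energy}
By Theorem \ref{thm:T} there is an orthonormal basis of joint eigenvectors of $H$, $P$ and all the $T(\theta)$.

\begin{theorem}\label{thm:Q}
Let $\Psi$ be a joint eigenvector, with eigenvalues $E$, $P$ and $t(\theta)$. There is a real entire function $Q$ such that, for all $\chi$,
\begin{equation}\label{eq:FQ}
F_\Psi(\theta;\chi)=2\pi c(\chi)\Psi(i\chi)\,Q(\theta).
\end{equation}
It satisfies $t(\theta)Q(\theta)=Q(\theta+i\delta)+Q(\theta-i\delta)$ and \eqref{eq:QQ}. It has finitely many zeros $\theta_a$ in the strip $|\Im\theta|\le\pi/2$, none of them on the boundary. With $Y(x)=|Q(x+\frac{i\pi}2-i\delta)|^2$ and $\mc L=\log(1+Y)$, we have inside the strip
\begin{equation}\label{eq:rep}
Q(\theta)=\prod_a\tanh\frac{\theta-\theta_a}2\ \exp\Big(-S(\theta)+\int_{\mb R}\frac{\mc L(x)\,dx}{2\pi\cosh(\theta-x)}\Big).
\end{equation}
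Finally,
\begin{equation}\label{eq:EP}
E-\frac1{12}\pm P=\frac{mr}{8\sin\delta}+m\sum_ae^{\pm\theta_a}-\frac m{2\pi}\int_{\mb R}e^{\pm x}\mc L(x)\,dx .
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{eq:TQ}, each $F=F_\Psi(\cdot;\chi)$ extends to an entire solution of Baxter's equation. Put $\hat t(\theta)=t(\theta)e^{S(\theta+i\delta)-S(\theta)}$. Choosing $\chi$ with $\Psi(\pm i\chi)\ne0$ in Proposition \ref{prop:asy}, we see that $\hat t$ is bounded on $\mb R$. By the periodicity of $t$ it is also bounded on $\mb R+i(\pi-\delta)$. Since $|t|\le\exp(Ce^{|\Re\theta|})$ and $\pi-\delta<\pi$, the Phragm\'en--Lindel\"of theorem shows that $\hat t$ is bounded between these lines. The function $g=e^SF$ satisfies
\[
g(\theta+i\delta)=\hat t(\theta)g(\theta)-e^{ir\sinh\theta}g(\theta-i\delta).
\]
This recursion and its mirror image show that $g$ is bounded for $|\Im\theta|\le\pi$. So the limits of Proposition \ref{prop:asy} are uniform on smaller strips.

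Fix $\chi$ with $\Psi(i\chi)\ne0$ and define $Q$ by \eqref{eq:FQ}. The left side of \eqref{eq:QQ} is the Casoratian of the two solutions $Q(\theta\pm\frac i2(\pi-\delta))$ of one difference equation. So it has period $i\delta$. It is bounded and tends to $1$ as $\Re\theta\to+\infty$. This proves \eqref{eq:QQ}.

Let $Q'$ be another solution of Baxter's equation, with $e^SQ'$ bounded for $|\Im\theta|\le\pi$. The Casoratian of $Q$ and $Q'$ tends to $0$ at both ends, so $Q'/Q$ has period $i\delta$. By \eqref{eq:QQ}, a translate of this ratio is the Casoratian of $Q'(\theta+\frac i2(\pi-\delta))$ and $Q(\theta-\frac i2(\pi-\delta))$. It is therefore entire and bounded, hence constant. This gives \eqref{eq:FQ} for all $\chi$. The function $t$ is real on $\Im\theta=(\pi-\delta)/2$, hence on $\mb R$ by periodicity. So the same uniqueness shows that $Q$ is real.

For $g=e^SQ$, equation \eqref{eq:QQ} says that $|g(x\pm\frac{i\pi}2)|^2=1+Y(x)$, and that $g^2\to1$ at both ends of the strip. So $g$ has finitely many zeros there and none on the boundary. Formula \eqref{eq:rep} is its Poisson--Jensen representation.

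To obtain \eqref{eq:EP}, we first show that $v_n/v_0\to1$ as $\theta\to\infty$. Let $v_n/v_0\to u_n\in[0,1]$ for all $n$, along a subsequence. Apply \eqref{eq:first} and \eqref{eq:FQ} to the ground state and to constant $\psi$, and subtract \eqref{eq:schr}. We find that
\begin{equation}\label{eq:un}
\sum_{n\ne0}(1-u_n)\,\partial_n\partial_{-n}\log\Psi_0(\psi)\quad\text{is independent of the constant }\psi .
\end{equation}
By analyticity this holds for all real constants $\psi$.

The function $\Psi_0$ is a limit of multiples of $K_L(\cdot,0)$. So it is log-concave, and no term in \eqref{eq:un} is positive. Next, $K_L(\phi,0)\exp(-\frac12\sum|n||\phi_n|^2)$ is a limit of partition functions of ferromagnets with boundary values $\phi$. By the FKG inequality, the Hessians of their logarithms have nonnegative off-diagonal entries. At a constant field they are translation invariant, so their symbols are maximal at $n=0$. Hence
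\[
\partial_n\partial_{-n}\log\Psi_0(\psi)\le|n|+\partial_0^2\log\Psi_0(\psi).
\]
For constant $\psi=i\chi$, the weight \eqref{eq:B} is symmetric under the exchange of $\beta\theta$ and $b\psi$. So, by \eqref{eq:FQ}, $\Psi_0(\psi)$ is proportional to $Q(b\psi/\beta)$. This decays double exponentially, so $\partial_0^2\log\Psi_0$ is not bounded below. Therefore \eqref{eq:un} forces $u_n=1$ for every $n$.

By \eqref{eq:schr}, the right side of \eqref{eq:first} is then $(1-\e(E+P))\Psi(\psi)+o(\e)$. With \eqref{eq:Zasy} this gives
\[
\log Q(\theta)=-\frac{r\,e^\theta}{4\sin\delta}-\frac2m\Big(E-\frac1{12}+P\Big)e^{-\theta}+o(e^{-\theta}),\qquad\theta\to+\infty .
\]
Comparison with \eqref{eq:rep} proves \eqref{eq:EP} with the upper sign. The lower sign comes from $\theta\to-\infty$.
\end{proof}

\section{Completeness}\label{sec:complete}
Three things remain to be shown: the zeros $\theta_a$ are real, a label determines $Q$ when $r\geq1$, and every label occurs exactly once. For the first two we use the classical arguments for the Bose gas \cite[Chap.~I]{KBI}, as is done in \cite[Section 4]{Tes} in the limit $R\to\infty$. We need them uniformly in the state.

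\subsection{The Bethe Ansatz equations}
Let $Q$ be as in Theorem \ref{thm:Q} and $g=e^SQ$. By the maximum principle, $\sup|g|^2\le1+e^{-r}\sup|g|^2$ on the strip $|\Im\theta|\le\pi/2$. Hence
\begin{equation}\label{eq:apriori}
|g|^2\le(1-e^{-r})^{-1},\qquad\|\mc L\|_\infty\le-\log(1-e^{-r}).
\end{equation}
At a zero with $\frac\pi2-\delta\le|\Im\theta_a|\le\frac\pi2$, equations \eqref{eq:QQ} and \eqref{eq:apriori} give
\begin{equation}\label{eq:edge}
1-e^{-r}\le\exp(-r\cos\delta\,\cosh\Re\theta_a).
\end{equation}
Put $\mathsf a(\theta)=Q(\theta+i\delta)/Q(\theta-i\delta)$.

\begin{lemma}\label{lem:real}
\begin{enumerate}[(a)]
\item If $r\ge1$, all the $\theta_a$ are real.
\item For any $r$, if all the $\theta_a$ are real, then they are simple, and \eqref{eq:TBA}--\eqref{eq:BA} hold for some label.
\item If $r\ge1$, equations \eqref{eq:TBA}--\eqref{eq:BA} have exactly one solution for each label.
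\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\theta=x+iy$ be a zero with largest imaginary part, and suppose $y>0$. By \eqref{eq:edge}, $y<\frac\pi2-\delta$. Thus $Q(\theta+i\delta)\ne0$, and Baxter's equation gives $\mathsf a(\theta)=-1$.

We compute $\log|\mathsf a(\theta)|$ from \eqref{eq:rep}. The term $S$ contributes $r\cosh x\sin y$. The zero $\theta_a$ contributes the logarithm of
\[
\Big|\frac{\sinh(\theta-\theta_a)+i\sin\delta}{\sinh(\theta-\theta_a)-i\sin\delta}\Big|\ge1 .
\]
Let $w(y)\le\|\mc L\|_\infty/2$ be the real part of the integral in \eqref{eq:rep} at $x+iy$. Since $w(y)/\cos y$ increases with $|y|$, we have
\[
w(y+\delta)-w(y-\delta)\ge-w(y-\delta)\,\frac{2\sin y\sin\delta}{\cos(y-\delta)}\ge-\|\mc L\|_\infty\sin y .
\]
As $\|\mc L\|_\infty<1\le r$, we get $|\mathsf a(\theta)|>1$, a contradiction.

(b) The ratio $Q(\theta-\frac{i\delta}2)/Q(\theta+\frac{i\delta}2)$ is holomorphic and bounded for $0\le\Im\theta\le\frac{\pi-\delta}2$. Its modulus is $1$ on the lower boundary. By \eqref{eq:QQ} it is less than $1$ on the upper boundary, hence also inside. So $|1/\mathsf a|<1$ on the line $\Im\theta=\frac\pi2-\delta$. The maximum principle gives $|1/\mathsf a|<1$ for $0<\Im\theta\le\frac\pi2-\delta$.

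By Hopf's lemma, $\mathsf a=(-1)^Ne^{-i\mathsf z}$ on $\mb R$ with $\mathsf z'>0$. Since $1+\mathsf a=tQ/Q(\cdot-i\delta)$, the zeros are simple. The numbers $\mathsf z(\theta_a)/2\pi$ increase strictly and lie in $\mb Z+\frac{N+1}2$. Computing $Y$ and $\mathsf z(\theta_a)$ from \eqref{eq:rep} gives \eqref{eq:TBA} and \eqref{eq:BA}.

(c) Fix real $\theta_a$. We have $\mathsf s<0$, $\mc K>0$ and $\int\mc K=1$. So every bounded solution of \eqref{eq:TBA} obeys the bound on $\mc L$ in \eqref{eq:apriori}. On the set of nonnegative functions with this bound, \eqref{eq:TBA} is a fixed point equation for a contraction with constant $e^{-r}$, as in \cite{FKS}. Thus $\mc L$ is a smooth function of the $\theta_a$.

Let $\mathsf n=Y/(1+Y)\le e^{-r}$ and $f=\sum_a\xi_a\mathsf s'(\theta_a-\cdot)$. The Jacobian of the left side of \eqref{eq:BA} has the quadratic form
\begin{multline*}
\sum_a\Big(r\cosh\theta_a+\frac{(\mathsf s''*\mc L)(\theta_a)}{2\pi}\Big)\xi_a^2+2\pi\sum_{a<c}\mc K(\theta_a-\theta_c)(\xi_a-\xi_c)^2\\
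+\frac1{2\pi}\int f\,(\mathsf n^{-1}-\mc K*)^{-1}f .
\end{multline*}
Since $\|\mathsf s''\|_1=O(\delta)$, it is positive definite for every $N$. The map defined by \eqref{eq:BA} differs from $(r\sinh\theta_a)_a$ by a bounded map. So it is a diffeomorphism of $\mb R^N$. The solution is ordered, because the left side of \eqref{eq:BA} is the value at $\theta_a$ of an increasing function.
\end{proof}

\subsection{Counting the states}
Fix $m$ with $r\ge1$ and let $b$ vary, with $\mu$ given by \eqref{eq:mass}. Define $Q_\bk$ and $E_\bk$ by \eqref{eq:rep} and \eqref{eq:energy}, using the solution of Lemma \ref{lem:real}(c). Let $\mc H_\bk$ be the span of the joint eigenvectors with $Q=Q_\bk$. We have proved that $L^2(\nu)=\bigoplus_\bk\mc H_\bk$.

The ground state has the empty label, because $F_{\Psi_0}(\theta;0)>0$ for real $\theta$. So, for $\Psi\in\mc H_\bk$,
\begin{equation}\label{eq:ratio}
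\frac{F_\Psi(\theta;\chi)}{F_{\Psi_0}(\theta;\chi)}=\mc R_\bk(\theta)\,\frac{\Psi(i\chi)}{\Psi_0(i\chi)},\qquad\mc R_\bk=\frac{Q_\bk}{Q_\emptyset}.
\end{equation}
No two of the functions $\mc R_\bk$ are proportional, and eigenfunctions are determined by their values at the fields $i\chi$. Hence an eigenfunction belongs to $\mc H_\bk$ as soon as the left side of \eqref{eq:ratio} is proportional to $\mc R_\bk$ for each $\chi$.

\begin{proposition}\label{prop:count}
For every label, $\dim\mc H_\bk=1$, and $P=\sum k_a$ on $\mc H_\bk$.
\end{proposition}
\begin{proof}
We show that all the objects involved extend continuously to $b=0$, where they can be computed.

\emph{The operators.} As $b\to0$ we have $\mu\sim m^2/16\pi b^2$ and $\alpha_0\sim m/8\pi b^2$. Subtract the constant $4\pi\mu$ from $H$, and the corresponding constant from the exponent of $B_\chi(\theta)$, with $\theta$ real. For a fixed value of the zero mode, the bulk and boundary interactions are then continuous in $b\in[0,b_0)$ in mean square. At $b=0$ they are
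\[
\frac{m^2}{4\pi}\int\wick{\phi^2}\,d^2z,\qquad
\frac m{2\pi}\int\Big(\frac{\cosh\theta}2\,\wick{\phi^2}-i\sinh\theta\,\chi\phi\Big)dx .
\]
Their real parts are convex functions of a Gaussian field, with bounded mean and variance. By \cite{PV}, a convex function $X$ of a Gaussian vector satisfies $\mb P(X<\mb EX-s\sqrt{\operatorname{Var}X})\le e^{-cs^2}$ for $s>1$, with $c$ absolute. So the Boltzmann weights are uniformly integrable. The zero mode is handled by log-concavity, as in Remark \ref{rem:lattice}.

It follows that the kernel $K_1$ is continuous in $b$ locally in measure. Its squared norm is a torus partition function, and is continuous too. So $e^{-H}$ is continuous in Hilbert--Schmidt norm. In the same way, $e^{-H}B_\chi(\theta)$ is locally bounded and weakly continuous. Hence the left side of \eqref{eq:ratio} converges along any convergent sequence of eigenvectors with bounded energies.

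\emph{The free theory.} At $b=0$ the Hamiltonian is a system of oscillators with frequencies $\omega_n=m\cosh\vartheta_n$, where $m\sinh\vartheta_n=n$. An eigenbasis is given by the vectors $\wick{\phi_{k_1}\cdots\phi_{k_N}}\,\Psi_0$, one for each label, with Wick ordering relative to the variances $1/2\omega_n$.

Put $t_n=\tanh\frac{\theta-\vartheta_n}2$. Under the Gaussian weight $\Psi_0B_\chi(\theta)\,d\nu_N$, the mode $\phi_n$ has mean and variance
\[
\frac{m\sinh\theta-n}{\omega_n+m\cosh\theta}\,i\chi_n=t_n\,i\chi_n,\qquad
\frac1{\omega_n+m\cosh\theta}=\frac{1-t_nt_{-n}}{2\omega_n}.
\]
By Wick's theorem these vectors satisfy \eqref{eq:ratio} with $\mc R_\bk=\prod_at_{k_a}$. So at $b=0$ each $\mc H_\bk$ is a line.

\emph{The Bethe Ansatz.} By uniqueness, the solution with label $\bk$ is continuous in $b>0$. Equation \eqref{eq:BA} can be written as
\[
r\sinh\theta_a=2\pi k_a+2\sum_{c\ne a}\arctan\frac{\sin\delta}{\sinh(\theta_a-\theta_c)}+O(\delta).
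\]
Let $b\to0$ along a sequence for which the roots converge, and group the roots according to their limits. Terms joining different groups disappear. The remaining terms are negative for the first root of a group and positive for the last. So the common limit $\vartheta$ satisfies $k_{\rm last}\le m\sinh\vartheta\le k_{\rm first}$. Hence $\theta_a\to\vartheta_{k_a}$.

Since $\mathsf s\to0$ uniformly, the contraction estimate gives $\mc L_\bk-\mc L_\emptyset\to0$. Thus $\mc R_\bk$ and $E_\bk-E_\emptyset$ are continuous on $[0,b_0)$. So is the expression for $P$ given by \eqref{eq:EP}, and its value at $b=0$ is $\sum k_a$.

Monotone iteration in \eqref{eq:TBA} gives $\mc L_\bk\le\mc L_\emptyset$. Therefore $E_\bk-E_\emptyset\ge m\sum\cosh\theta_a$. By \eqref{eq:BA}, only finitely many labels have $E_\bk-E_\emptyset$ below a given bound, uniformly in $b$.

\emph{Conclusion.} Let $b_j\to b$. An orthonormal family in $\mc H_\bk(b_j)$ converges, along a subsequence, to an orthonormal family of eigenvectors. These lie in $\mc H_\bk(b)$, by the criterion after \eqref{eq:ratio}. So each $\dim\mc H_\bk$ is upper semicontinuous in $b$.

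Choose a bound different from all the numbers $E_\bk(b)-E_\emptyset(b)$. The number of eigenvalues with excitation energy below it is constant near $b$. It is the sum of $\dim\mc H_\bk$ over a fixed finite set of labels. Hence each term is locally constant on $[0,b_0)$, and so equals $1$. The momentum is an integer and is continuous in $b$, so it equals $\sum k_a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For $r\ge1$ the theorem follows from Theorem \ref{thm:Q}, Lemma \ref{lem:real} and Proposition \ref{prop:count}. Now fix $b$ and let $\mu$ vary.

The operators $H(\mu)$ form a self-adjoint holomorphic family of type (B) with compact resolvent. So there is a complete system of eigenvalues and eigenprojections which is real analytic on $(0,\infty)$ \cite[Chap.~VII]{Kato}. On each of these families of spaces, $P$ and the self-adjoint $T(\theta)$ act by commuting matrices which are analytic in $\mu$. Applying Rellich's theorem repeatedly, we obtain an analytic orthonormal basis of joint eigenvectors. By \eqref{eq:FQ} and Baxter's equation, the function $Q$ of each basis vector depends continuously on $\mu$.

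Its zeros in the strip stay in a bounded set, locally uniformly in $\mu$. For the zeros near the boundary this is \eqref{eq:edge}. The other zeros satisfy $\Re\cosh\theta_a\ge\sin\delta\,\cosh\Re\theta_a$, and are bounded by \eqref{eq:EP}. No zero lies on the boundary, so their number is constant.

The set of $\mu$ for which all these zeros are real is closed. It is also open, because $Q$ is real and the zeros are then simple, by Lemma \ref{lem:real}(b). It contains the range $r\ge1$, so it is all of $(0,\infty)$. Thus \eqref{eq:TBA}--\eqref{eq:BA} hold for all $\mu$, and by continuity the label and the momentum of each basis vector are constant. Formula \eqref{eq:energy} follows from \eqref{eq:EP}. \qed

\begin{example}
As $R\to\infty$ we have $\mc L=O(e^{-mR})$. Up to exponentially small terms, the spectrum above the vacuum therefore consists of the numbers $m\sum\cosh\theta_a$, where the $\theta_a$ are real and distinct and solve
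\[
e^{imR\sinh\theta_a}\prod_{c\ne a}\frac{\sinh(\theta_a-\theta_c)-i\sin\delta}{\sinh(\theta_a-\theta_c)+i\sin\delta}=1 .
\]
These are the quantization conditions for a single species of particles of mass $m$, with the factorized scattering amplitude of the bootstrap \cite[(1.5)]{Zam06}. There are no other states.
\end{example}

\appendix
\section{Proof of Lemma \ref{lem:tree}}\label{app}
In this appendix constants are absolute unless they carry an index. We write $M=M^\tau$, and we orient the cylinder so that the nearer end is $t=0$.

\subsection{The stopping rule}
Identify $\mb T$ with $[0,2\pi)$ and cut it into $64$ equal intervals. Halve a dyadic interval $I$ whenever $\kappa\,\omega(|I|)M(I)^2>1$. The process stops, because $M$ has no atoms. Let $\mc N$ be the number of resulting cells, and let $\mathsf w=(\kappa\,\omega(|J|))^{1/2}$ on the cell $J$. Then $\int\mathsf w\,dM\le\mc N$.

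For an endpoint $x$ of one of the arcs, let $g(x)$ be the number of dyadic intervals which contain the cell of $x$ but not the arc. The function $\omega$ is increasing, and $\omega(2s)\le4^{b^2}\omega(s)$. Hence
\[
\kappa\,\omega(y-x)\le2^{b^2(g(x)+g(y))}\mathsf w(x)\mathsf w(y).
\]
Fewer than $2\mc N$ dyadic intervals contain a cell. Each is counted for at most two endpoints, since the arcs are disjoint. So $\sum g\le4\mc N$, which proves the product inequality.

Fix one of the $64$ intervals $I_0$ and a sign, say $+$. Let $\mc T$ be the tree of dyadic intervals $I\subset I_0$ with $4\kappa\,\omega(|I|)M^\tau_+(I)^2>1$. Then $\mc N-64$ is at most the total size of the $128$ trees obtained in this way. There are at most $4^j$ trees with $j$ vertices. By H\"older's inequality, it therefore suffices to prove the following. For each integer $n$, if $b$ is small enough, then every nonempty finite tree $\mathsf T$ satisfies
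\begin{equation}\label{eq:peierls}
\mb E\big[\mathbf 1_{\mc T=\mathsf T}\,e^{-\mu A/a}\big]\le C_{n,a,\mu}\,2^{(1-2n)|\mathsf T|}.
\end{equation}

\subsection{Reduction to a Gaussian integral}
Let $\mathsf T$ have $l$ leaves, and hence $l-1$ branching vertices. For $I\in\mathsf T$, let $D_I$ be the disc of radius $|I|/4$ centred at height $\tau+|I|$ over the midpoint of $I$. These discs are disjoint. Inside each of them, decompose $\Phi$ into a Dirichlet field and an independent harmonic function, and condition on all the Dirichlet fields.

Jensen's inequality on the concentric disc of half the radius gives
\[
A_+(D_I)\ge|I|^{2\beta}\,a_I\,e^{\gamma\Phi(\pi_I)} .
\]
Here $|I|^{2\beta}a_I$ is the chaos mass of the smaller disc for the Dirichlet field, and $\pi_I$ is the normalized chaos swept out to $\partial D_I$. The $a_I$ are independent, and $\mb Ea_I^{-n}\le C_n$ for all $\gamma\le1$, by Kahane's convexity inequality \cite{RV}. The logarithmic potential of $\pi_I$ has Lipschitz constant $C/|I|$.

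We use the inequality $e^{-x}\le(n/x)^n$ at the branching vertices, and the inequality defining $\mc T$ at the leaves. The left side of \eqref{eq:peierls} is then at most
\begin{equation}\label{eq:red}
(4\kappa)^{nl}\Big(\frac{C_{n,a}}{\mu^n}\Big)^{l-1}\sup_{\pi}\ \mb E\Big[\prod_{\text{leaves }J}\omega(|J|)^nM^\tau_+(J)^{2n}\prod_{\text{branching }I}|I|^{-2\beta n}e^{-n\gamma\Phi(\pi_I)}\Big].
\end{equation}
The expectation is an integral over $2n$ points $x$ in each leaf. The integrand is the exponential of a Coulomb energy, from which the self-energies of the points are omitted. The total charge is
\begin{equation}\label{eq:charge}
b\sum_{\text{leaves }J}\ \sum_{x\in J}(\delta_x-\pi_J)+n\gamma\sum_{I'\text{ child of }I}(\pi_{I'}-\pi_I)+n\gamma\,\pi_{I_0}.
\end{equation}

\subsection{The energy}
Attach each neutral term of \eqref{eq:charge} to its vertex $J$ or $I$. A term attached to $I$ is supported in the box $[\tau,\tau+2|I|]\times I$. In the region concerned, $G(z,z')$ equals $-\log|z-z'|-\varsigma\log|z+\bar z'|$ up to a uniformly smooth function. The reflected term obeys the same derivative bounds as the direct one.

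The root charge has a bounded potential, and so contributes $O(b^2n^2|\mathsf T|)$. Now consider two neutral terms, without their prefactors, attached to vertices with $|I|\ge|J|$. Put $s=\dist(I,J)$.

If $I$ is not a leaf, their interaction is at most $C|I||J|/(|I|+s)^2$. For fixed $J$, the sum of these bounds over all dyadic $I$ with $|I|\ge|J|$ is bounded.

If $I\ne J$ is a leaf, it is disjoint from $J$. When $s\ge|J|$, the interaction is at most
\[
\frac{C|I||J|}{s(s+|I|)}= C|J|\int_I\frac{dy}{\dist(y,J)^2}.
\]
The leaves are disjoint, so these bounds also have a bounded sum. At most two leaves $I$ have $s<|J|$. For them the interaction is at most $C$, unless the second term is $\delta_x-\pi_J$. In that case it is at most $C+2\log(|J|/\dist(x,\partial J))$.

Finally, consider the terms attached to one leaf $J$. Put $v=-\log|J|-\varsigma\log(|J|+d)$. Both $G(x,\pi_J)$ and $G(\pi_J,\pi_J)$ equal $v+O(1)$, and $G(x,x')\le v+2\log(|J|/|x-x'|)+C$. The coefficient of $v$ in the energy is
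\[
b^2\big(n(2n-1)-4n^2+2n^2\big)=-nb^2,
\]
and $\omega(|J|)e^{-b^2v}=|J|^{2b^2}$.

For small $b$ all the logarithmic singularities are integrable. So the expectation in \eqref{eq:red} is at most
\[
C_n^{\,l}\,e^{Cb^2n^2|\mathsf T|}\prod_{\text{leaves }J}|J|^{2\beta n}\prod_{\text{branching }I}|I|^{-2\beta n}
=C_n^{\,l}\,e^{Cb^2n^2|\mathsf T|}\big(2^{1-|\mathsf T|}|I_0|\big)^{2\beta n}.
\]
Since $\kappa/\mu=\sin\pi b^2$, for small $b$ the factor $(\kappa/\mu)^{n(l-1)}$ absorbs all the constants raised to the power $l-1$. For small $b$ we also have $e^{Cb^2n^2}\le2$. This proves \eqref{eq:peierls}, with a threshold for $b$ which does not depend on $\mu$ or $\tau$. \qed

\end{document}
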